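\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\title{The undecidability of amalgamation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Forb}{Forb}
\DeclareMathOperator{\Csp}{CSP}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\md}{\mathsf d}
\newcommand{\mk}{\mathsf k}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\begin{abstract}
For relational signatures of arity two, one can decide whether a class of finite structures given by finitely many forbidden substructures has the amalgamation property. We prove that this is undecidable for a fixed signature of arity three. Over the same signature, Lachlan's problem is undecidable as well: no algorithm determines whether some homogeneous structure contains finitely many given finite structures and omits finitely many others.
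\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

An \emph{amalgamation class} is a non-empty class $\cC$ of finite structures in a finite relational signature which is closed under isomorphisms and induced substructures and has the \emph{amalgamation property}: whenever $A,B\in\cC$ induce the same structure on $C=A\cap B$, there are embeddings of $A$ and $B$ into some $D\in\cC$ which agree on $C$. We allow $C$ to be empty; this special case is the \emph{joint embedding property}. If the embeddings can always be chosen so that their images meet only in the image of $C$, then $\cC$ has \emph{strong amalgamation}. By Fra\"iss\'e's theorem (cf.~\cite{Hodges}), every amalgamation class is the class of finite structures embeddable in a countable \emph{homogeneous} structure $M$, its \emph{Fra\"iss\'e limit}, and conversely. The limit has the \emph{extension property}: for $A\in\cC$, every embedding of a substructure of $A$ into $M$ extends to an embedding of $A$.

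For a set $\cN$ of finite structures, we write $\Forb(\cN)$ for the class of finite structures into which no member of $\cN$ embeds. Such a class is \emph{finitely bounded} if $\cN$ can be chosen finite. Equivalently, it consists of the finite models of a universal sentence, and either description can be computed from the other. Finitely bounded amalgamation classes are the usual way of specifying a homogeneous structure by finite data. They also delimit the central conjecture of infinite-domain constraint satisfaction, which is stated by Bodirsky, Pinsker, and Pongr\'acz in their paper on projective clone homomorphisms.

\begin{conj}[Bodirsky and Pinsker; see {\cite[Conjecture~1.2]{BPP}}]\label{conj:BP}
Consider a structure of finite signature with a first-order definition in the Fra\"iss\'e limit of a finitely bounded amalgamation class, and let $\Gamma$ be its model-complete core. Then $\Csp(\Gamma)$ is in P, unless the polymorphism clone of some expansion of $\Gamma$ by finitely many constants has a continuous homomorphism to the clone of projections, in which case $\Csp(\Gamma)$ is NP-complete.
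\end{conj}

The dividing line in this conjecture is by now well understood algebraically~\cite{BartoPinsker,KarlPinsker}, and under an additional Ramsey hypothesis there are algorithms which answer questions about its templates~\cite{BPT,FellerPinsker}. These algorithms receive a finite set $\cN$ and take it on trust that $\Forb(\cN)$ is an amalgamation class. Whether the structures of the conjecture can be recognized in the first place is the \emph{amalgamation problem} (cf.~\cite{Book,Rydval}).

\begin{quest}\label{quest:AP}
Is there an algorithm which decides, given a finite set $\cN$ of finite structures, whether $\Forb(\cN)$ has the amalgamation property?
\end{quest}

It suffices to amalgamate one-point extensions of a common substructure. If all relations are at most binary, there are boundedly many ways to do so, and this yields the following.

\begin{prop}[see~\cite{Lachlan,ASNP}]\label{prop:binary}
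Question~\ref{quest:AP} has a positive answer for signatures of arity at most two.
\end{prop}

For higher arities, Rydval~\cite{Rydval} proved that the problem is 2NEXPTIME-hard when the class is given by a universal sentence. He also obtained a decision procedure under the hypothesis that finitely bounded Ramsey expansions can always be computed. Lower bounds for Horn sentences appear in~\cite{RydvalHorn}. The joint embedding property is undecidable by a theorem of Braunfeld~\cite{Braunfeld}. Amalgamation is a much more restrictive condition, since it leaves only finitely many types of tuples of each length, and in particular rules out the definable grids from which undecidability is usually obtained.

A companion question comes from the classification of homogeneous structures. The classification proofs proceed by showing that an amalgamation class which contains certain structures must contain one of certain others. Lachlan asked whether such implications can be checked mechanically.

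\begin{quest}[Lachlan~\cite{Lachlan}; cf.~\cite{Cherlin}]\label{quest:Lachlan}
Is there an algorithm which decides, given finite sets $\cA$ and $\cN$ of finite structures, whether every amalgamation class containing $\cA$ contains a member of $\cN$?
\end{quest}

\section{Results}
\label{sect:results}

We answer Questions~\ref{quest:AP} and~\ref{quest:Lachlan} in the negative, by a single construction.

\begin{thm}\label{thm:main}
There exist a finite relational signature $\tau$ of maximal arity three and an algorithm which computes, from a Turing machine, finite sets $\cA$ and $\cN$ of finite $\tau$-structures with $\cA\subseteq\Forb(\cN)$ such that the following hold.
\begin{itemize}
\item If the machine does not halt on the empty input, then $\Forb(\cN)$ has strong amalgamation.
\item If it halts, then there is no amalgamation class $\cC$ with $\cA\subseteq\cC\subseteq\Forb(\cN)$.
\end{itemize}
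In both cases $\Forb(\cN)$ has the joint embedding property.
\end{thm}

\begin{cor}\label{cor:main}
Over the signature $\tau$, the problem in Question~\ref{quest:AP} is $\Pi^0_1$-complete, and so is its variant for strong amalgamation. The problem in Question~\ref{quest:Lachlan} is $\Sigma^0_1$-complete.
\end{cor}

By Proposition~\ref{prop:binary}, the arity three is optimal for the amalgamation problem. The corollary implies that the size of a smallest failure of amalgamation has no computable bound in terms of $\cN$. It also implies that the sets of bounds which present the structures of Conjecture~\ref{conj:BP} cannot be recursively enumerated. We do not settle the conjecture itself.

The main step is to construct a fixed finitely bounded amalgamation class $\cK$ in which a successor function is not definable, but can be forced to appear in the solutions of a colouring problem. We start with graphs in which the edges at each vertex are grouped into \emph{directions}, in such a way that the edges can always be oriented using only one outgoing direction per vertex (Section~\ref{sect:directions}). We place such graphs on the children of the nodes of a tree, and let each direction point to later levels of the tree (Section~\ref{sect:class}). The resulting class $\cK$ has only ternary relations. An orientation selects at most one direction at each node, and hence defines a partial successor function along each branch. In a complete binary tree, every orientation produces a long successor chain, namely on the branch of the winner of a knockout tournament. Pairs of positions in such a chain form a grid, so it is undecidable whether all members of $\cK$ can be coloured according to given local rules (Section~\ref{sect:tilings}).

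In Section~\ref{sect:reduction} we build a class in which amalgamating two points requires such a colouring, while all other instances of amalgamation are easy. We also arrange that finitely many structures generate all the difficult instances.

Several ingredients have precedents. Orientations of bounded out-degree were used to expose an undefinable function by Evans, Hubi\v{c}ka, and Ne\v{s}et\v{r}il~\cite{EHN}, in $\omega$-categorical sparse graphs. Trees whose nodes carry further tree-like structures occur in the work of Bhattacharjee and Macpherson~\cite{BM}. The idea of turning the existence of expansions into an instance of amalgamation is due to Rydval~\cite{Rydval}. Forcing the outcome of an amalgamation by auxiliary points is a standard device in classification proofs~\cite{LW,Cherlin}. Apart from Fra\"iss\'e's theorem, the only result we use without proof is the undecidability of the domino problem.

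Some remaining questions are collected in Section~\ref{sect:open}.

\section{Direction Systems}
\label{sect:directions}

\begin{defn}
A \emph{graph with directions} is an undirected loopless graph together with a partition of the neighbourhood of each vertex $s$ into non-empty sets, the \emph{directions at $s$}. Directions at different vertices are regarded as different. We write $\delta_s(a)$ for the direction at $s$ containing the neighbour $a$. A \emph{direction system} is a graph with directions satisfying
\begin{itemize}
\item[(D)] if $a,b$ are neighbours of $s$ with $\delta_s(a)\neq\delta_s(b)$, then $a,b$ are adjacent and $\delta_a(b)=\delta_a(s)$.
\end{itemize}
A walk $v_0,\dots,v_r$ with $r\geq1$ is \emph{straight} iff $\delta_{v_i}(v_{i-1})\neq\delta_{v_i}(v_{i+1})$ for all $0<i<r$. It \emph{starts} in the direction $\delta_{v_0}(v_1)$.
\end{defn}

For example, the complete graph on the vertices of a tree becomes a direction system if the directions at $s$ are the components left by deleting $s$ from the tree. Any set $U$ of vertices of a direction system carries an \emph{induced} direction system, obtained by intersecting the directions with $U$ and discarding those which become empty. A direction at $s$ is \emph{visible in $U$} iff $s\in U$ and the direction meets $U$.

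By (D) and its mirror image $\delta_b(a)=\delta_b(s)$, deleting an interior vertex from a straight walk in a direction system leaves a straight walk which starts in the same direction. Hence the ends of a straight walk are adjacent, and in particular distinct.

\begin{lem}\label{lem:orient}
The edges of a direction system with finitely many edges can be oriented so that all out-neighbours of any vertex lie in a single direction at that vertex.
\end{lem}
\begin{proof}
We use induction on the number of edges, and may assume that there is an edge. Some vertex $s$ has exactly one direction. Otherwise a straight walk could be prolonged indefinitely, and would contain a straight walk with equal ends. Orient all edges at $s$ away from $s$, and apply the induction hypothesis to the system induced on the other vertices.
\end{proof}

\begin{lem}\label{lem:diramalgam}
Suppose that direction systems on $N_1$ and $N_2$ induce the same system on $N_0=N_1\cap N_2$. Then there is a direction system on $N_1\cup N_2$ which induces the given ones and has the following properties.
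\begin{itemize}
\item[(i)] Adjacent vertices are connected by a walk in the union of the two given graphs.
\item[(ii)] Every direction is visible in $N_1$ or in $N_2$. If it is visible in both, then it is visible in $N_0$.
\end{itemize}
\end{lem}
\begin{proof}
Let $H$ be the union of the two graphs. At a vertex of $N_0$, merge a direction of the first system with a direction of the second iff they have a vertex in common, and keep all other directions. Since the systems agree on $N_0$, this makes $H$ a graph with directions which induces the given systems and satisfies (ii).

Consider a straight walk in $H$. If three consecutive vertices lie in the same $N_i$, then we can delete the middle one, keeping the walk straight and keeping its starting direction. Repeat this as long as possible. Afterwards, any three consecutive vertices include one from $N_1\setminus N_0$ and one from $N_2\setminus N_0$. These two are not adjacent, so they are the outer ones, and the middle one lies in $N_0$. This cannot hold for two successive triples. Hence what remains is either an edge, or a walk of length two between $N_1\setminus N_0$ and $N_2\setminus N_0$. We draw two conclusions. First, no straight walk in $H$ has equal ends. Second, if a straight walk from $u$ to $v$ has both ends in the same $N_i$, then $u,v$ are adjacent and the walk starts in $\delta_u(v)$.

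Any two straight walks in $H$ from $u$ to $v$ start in the same direction: otherwise the reverse of one followed by the other would be a straight walk from $v$ to $v$. We may therefore join $u$ and $v$ whenever there is a straight walk from $u$ to $v$, and add $v$ to the direction at $u$ in which this walk starts. By the second conclusion nothing changes inside $N_1$ or inside $N_2$. So the result induces the given systems and satisfies (i) and (ii).

To verify (D), suppose that straight walks from $s$ to $a$ and from $s$ to $b$ start in different directions. The reverse of the first followed by the second is a straight walk from $a$ to $b$, and it starts in $\delta_a(s)$.
\end{proof}

\section{A Ternary Amalgamation Class}
\label{sect:class}

\subsection{Hierarchies}

Let $A$ be a finite set, whose elements we call \emph{points}. A \emph{level function} on $A$ is a symmetric map $d\colon A^2\to\Q\cup\{\infty\}$ such that $d(o,p)=\infty$ iff $o=p$, and such that $d(o,p)>\lambda$ defines an equivalence relation for every $\lambda\in\Q$. We think of the points as the branches of a tree, and of $d(o,p)$ as the level at which $o$ and $p$ part.

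The \emph{node} $[o]_\lambda$ is the pair consisting of $\lambda\in\Q$ and the class of $o$ in this equivalence relation. We say that it \emph{contains} the points of that class. For $\mu>\lambda$, the node $[o]_\mu$ lies \emph{above} $[o]_\lambda$. The nodes $[o]_\lambda$ and $[p]_\lambda$ are \emph{siblings} iff $d(o,p)=\lambda$. Only finitely many nodes have siblings.

\begin{defn}
A \emph{hierarchy} on $A$ consists of
\begin{itemize}
\item a level function $d$ on $A$;
\item a direction system on the set of nodes in which only siblings are adjacent;
\item for every direction $\delta$ at a node $s$, a set $\Phi(\delta)$ of nodes above $s$, none of which lies above another. We call $\Phi(\delta)$ the \emph{front} of $\delta$.
\end{itemize}
\end{defn}

Let $o\neq p$ and $\lambda=d(o,p)$. We call $o,p$ \emph{linked}, and write $o\sim p$, iff $[o]_\lambda$ and $[p]_\lambda$ are adjacent. In that case $\delta(o,p)$ denotes the direction at $[o]_\lambda$ containing $[p]_\lambda$. We define a relation $F$ and a function $k$ as follows:
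\begin{itemize}
\item $F(o,p,q)$ holds iff $o\sim p$, $o\sim q$, and $\delta(o,p)=\delta(o,q)$;
\item $k(o,p)=\mu$ if $o\sim p$ and $[o]_\mu\in\Phi(\delta(o,p))$. There is at most one such $\mu$. In all remaining cases, including $o=p$, we set $k(o,p)=\infty$.
\end{itemize}
A hierarchy is determined by $d$, $k$, and $F$. Moreover, for all points $o,p,u$,
\begin{equation}\label{eq:coherence}
d(o,p)<d(o,u)\ \Rightarrow\ d(u,p)=d(o,p),\qquad
k(o,p)<d(o,u)\ \Rightarrow\ k(u,p)=k(o,p).
\end{equation}
The first implication holds for every level function. For the second, note that $o$ and $u$ lie in the same nodes up to and including the level $k(o,p)>d(o,p)$.

A hierarchy on $A$ \emph{restricts} to any $C\subseteq A$. We identify the nodes of $C$ with those nodes of $A$ which contain a point of $C$, take the induced direction system, and intersect the fronts with this set of nodes. The effect on $d$, $k$, and $F$ is ordinary restriction.

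\begin{lem}\label{lem:hieramalgam}
If hierarchies on $A$ and $B$ have the same restriction to $C=A\cap B\neq\emptyset$, then both are restrictions of a hierarchy on $A\cup B$.
\end{lem}
\begin{proof}
For $a\in A\setminus C$ and $b\in B\setminus C$, set
$$d(a,b):=\max_{c\in C}\,\min\{d(a,c),d(c,b)\}.$$
For each $\lambda$, the relation $d>\lambda$ on $A\cup B$ is then the equivalence relation generated by the corresponding relations on $A$ and on $B$. So $d$ is a level function. Write $N_A,N_B,N_C$ for the sets of nodes containing a point of $A,B,C$, respectively. Every node lies in $N_A\cup N_B$, and $N_A\cap N_B=N_C$. If one node lies above another, then both lie in $N_A$ or both lie in $N_B$.

Apply Lemma~\ref{lem:diramalgam} to the direction systems on $N_A$ and $N_B$. Distinct nodes connected by a sequence of siblings are siblings, so by (i) only siblings are adjacent.

A direction which is visible in only one of $N_A,N_B$ keeps its front from that side. By (ii), any other direction is visible in $N_C$, and so its two given fronts have the same intersection with $N_C$. We take their union. This union meets $N_A$ in the first front and $N_B$ in the second. Hence none of its nodes lies above another, and the resulting hierarchy has the required restrictions.
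\end{proof}

\subsection{The class $\cK$}

We now forget the numerical levels, and only remember how they compare along each single branch. With every point $p$ we associate two formal symbols $\md p$ and $\mk p$, called \emph{marks}. In a hierarchy, we put $\ell_o(\md p):=d(o,p)$ and $\ell_o(\mk p):=k(o,p)$. For marks $\alpha,\beta$ we write $\alpha\leq_o\beta$ iff $\ell_o(\alpha)\leq\ell_o(\beta)$.

Let $\sigma$ be the signature with five ternary symbols: $F$, and one symbol for each of
$$\md p\leq_o\md q,\qquad \md p\leq_o\mk q,\qquad \mk p\leq_o\md q,\qquad \mk p\leq_o\mk q,$$
viewed as relations in $(o,p,q)$. Thus every hierarchy \emph{induces} a $\sigma$-structure on its points. We use the notation $\leq_o$ in arbitrary $\sigma$-structures, with $<_o$ and $\approx_o$ for the associated strict relation and equivalence. We also write $o\sim p$ for $F(o,p,p)$.

\begin{defn}
Let $\cK$ be the class of finite $\sigma$-structures which satisfy the following for all points $o,p,q,u$ and all marks $\alpha,\beta$.
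\begin{itemize}
\item[(K1)] $\leq_o$ is a total preorder on the marks, $\md o$ is a greatest element, and $\md p<_o\mk p$ if $p\neq o$.
\item[(K2)] If $\alpha\leq_o\beta<_o\md u$, then $\alpha\leq_u\beta<_u\md o$.
\item[(K3)] $F(o,\cdot,\cdot)$ is symmetric and transitive, and $\sim$ is symmetric and irreflexive.
\item[(K4)] If $F(o,p,q)$, then $\md p\approx_o\md q$ and $\mk p\approx_o\mk q$. If $o\not\sim p$, then $\mk p\approx_o\md o$.
\item[(K5)] If $F(o,p,q)$ and $\md p<_o\md u$, then $F(u,p,q)$. If $o\sim p$ and $\md o<_p\md q$, then $F(o,p,q)$.
\item[(K6)] If $o\sim p$, $o\sim q$, $\md p\approx_o\md q$, and not $F(o,p,q)$, then $F(p,o,q)$.
\end{itemize}
\end{defn}

These conditions form a universal sentence. They hold in every structure induced by a hierarchy: (K2) follows from~\eqref{eq:coherence}, (K5) says that $F$ depends only on the nodes involved, (K6) is (D), and the others are immediate from the definitions. The next lemma contains the converse, as the case $C=\emptyset$.

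\begin{lem}\label{lem:extend}
Let $A\in\cK$ and let $C$ be a substructure of $A$. Every hierarchy inducing $C$ is the restriction of a hierarchy inducing $A$.
\end{lem}
\begin{proof}
Applying (K2) in both directions shows that the marks $<_o\md u$ are exactly the marks $<_u\md o$, and that $\leq_o$ and $\leq_u$ agree on them. We also have
\begin{equation}\label{eq:isosceles}
\md v<_o\md u\ \Rightarrow\ \md o\approx_v\md u.
\end{equation}
Indeed, $\md u<_v\md o$ would give $\md u<_o\md v$, and $\md o<_v\md u$ would give $\md o<_u\md v$, whereas $\md v<_u\md o$.

We first construct maps $\ell_o$, for $o\in A$, from the marks of $A$ to $\Q\cup\{\infty\}$ such that
\begin{itemize}
\item[(a)] $\alpha\leq_o\beta$ iff $\ell_o(\alpha)\leq\ell_o(\beta)$, and $\ell_o(\md o)=\infty$;
\item[(b)] $\ell_o(\md u)=\ell_u(\md o)$, and $\ell_o(\alpha)=\ell_u(\alpha)$ whenever $\alpha<_o\md u$;
\item[(c)] for $o\in C$, the map $\ell_o$ extends the one given by the hierarchy on $C$.
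\end{itemize}
We treat the points one at a time, beginning with those of $C$. For the first point, (a) and (c) can be achieved because $\Q$ is dense and unbounded.

Let $o$ be a later point, and choose an earlier point $u$ for which $\md u$ is $\leq_o$-maximal. Put $\ell_o(\alpha):=\ell_u(\alpha)$ for $\alpha<_o\md u$, and $\ell_o(\alpha):=\ell_u(\md o)$ for $\alpha\approx_o\md u$. This defines $\ell_o$ on a proper initial segment of the marks, with rational values and in accordance with (a). If $o\in C$, then $u\in C$, and these values agree with the given ones by~\eqref{eq:coherence} and the symmetry of $d$. So we can extend $\ell_o$ to all marks subject to (a) and (c).

Condition (b) is symmetric in the two points, and holds for $o,u$ by construction. Let $v$ be any other earlier point. We check that $\ell_o(\md v)=\ell_v(\md o)$.
\begin{itemize}
\item If $\md v<_o\md u$, then $\ell_o(\md v)=\ell_u(\md v)=\ell_v(\md u)=\ell_v(\md o)$ by~\eqref{eq:isosceles}.
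\item If $\md v\approx_o\md u$ and $\md o<_u\md v$, then $\ell_o(\md v)=\ell_u(\md o)=\ell_v(\md o)$ by (b) for $u,v$.
\item Otherwise, by (K2), we have $\md v\approx_o\md u$, $\md o\approx_u\md v$, and $\md o\approx_v\md u$. Consequently, $\ell_o(\md v)=\ell_u(\md o)=\ell_u(\md v)=\ell_v(\md u)=\ell_v(\md o)$.
\end{itemize}
Now let $\alpha<_o\md v$. Then $\alpha<_u\md v$: in the first case by (K2), and in the other two because $\alpha<_u\md o\leq_u\md v$. Hence $\ell_o(\alpha)=\ell_u(\alpha)=\ell_v(\alpha)$. This completes the construction of the maps $\ell_o$.

Set $d(o,p):=\ell_o(\md p)$ and $k(o,p):=\ell_o(\mk p)$. By (b), $d$ is symmetric and~\eqref{eq:coherence} holds. Together with (K1), this shows that $d$ is a level function. For $d(o,p)=d(o,q)=\lambda\in\Q$, declare $[p]_\lambda$ and $[q]_\lambda$ to be neighbours of $[o]_\lambda$ in the same direction iff $F(o,p,q)$. By (K3) and (K5), this does not depend on the representatives and defines a graph with directions. By (K4) and (K6) it is a direction system, and it induces the given relation $F$.

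For a direction $\delta$ at a node $s$ of level $\lambda$, let $\Phi(\delta)$ consist of all nodes $[o]_{k(o,p)}$ with $[o]_\lambda=s$, $[p]_\lambda\in\delta$, and $k(o,p)<\infty$. These lie above $s$ by (K1). Suppose that $[u]_\mu\in\Phi(\delta)$ and $[q]_\lambda\in\delta$. Then $\mu=k(o,p)<d(o,u)$ for some $o,p$ as above. So $k(u,p)=\mu$ by~\eqref{eq:coherence}, and $k(u,q)=\mu$ by (K4). It follows that no point lies in two nodes of $\Phi(\delta)$, and that the fronts give back the function $k$ on linked pairs. On the other pairs $k=\infty$ by (K4). We have obtained a hierarchy inducing $A$. Its restriction to $C$ has the given $d$, $k$, and $F$, and so it is the given hierarchy.
\end{proof}

\begin{prop}\label{prop:K}
$\cK$ is a finitely bounded amalgamation class.
\end{prop}
\begin{proof}
Let $A,B\in\cK$ agree on $C=A\cap B\neq\emptyset$. By Lemma~\ref{lem:extend}, some hierarchy induces $C$, and it extends to hierarchies inducing $A$ and $B$. Lemma~\ref{lem:hieramalgam} then provides an amalgam. All one-point members of $\cK$ are isomorphic, so joint embedding follows by amalgamating over a point.
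\end{proof}

\section{Colourings and Tilings}
\label{sect:tilings}

\begin{defn}
A \emph{tiling problem} consists of a number $n\geq1$ and a set $P$ of $n\times n$ matrices over $\{0,1\}$. A map $f$ from a subset of $\Z^2$ to $\{0,1\}$ \emph{avoids} $P$ iff no block $(f(r+i,s+j))_{1\leq i,j\leq n}$ within its domain belongs to $P$. We call $P$ \emph{solvable} iff some $f\colon\Z^2\to\{0,1\}$ avoids $P$.
\end{defn}

By compactness, $P$ is solvable iff for every $m$ some map on $\{1,\dots,m\}^2$ avoids $P$.

\begin{thm}[Berger~\cite{Berger}; cf.~\cite{Robinson}]\label{thm:Berger}
From a Turing machine one can compute a tiling problem which is solvable if and only if the machine does not halt on the empty input.
\end{thm}

The theorem is usually stated for Wang tiles $1,\dots,t$. To pass to two symbols, code the tile $j$ by the horizontal word $110^j10^{t+1-j}$. Put $n:=3(t+4)$, and let $P$ consist of the matrices which do not occur in the code of a correctly tiled rectangle of width $4$ and height $n$. The code of a tiling of the plane avoids $P$. Conversely, in a map on $\Z^2$ avoiding $P$ the factors $11$ form equally spaced full columns, and the words which they start decode to a tiling.

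For the rest of the paper we fix a tiling problem $P$ with matrices of size $n$, and put $b:=n^2+2n$.

\begin{defn}
A \emph{colouring} of $A\in\cK$ is a pair of maps $\chi,\theta\colon A^3\to\{0,1\}$. We write $o\to p$ iff $\chi(o,p,p)=1$. An \emph{$o$-chain} is a sequence $p_1,\dots,p_r$ such that $o\to p_i$ for all $i$, and $\mk p_i\approx_o\md p_{i+1}$ for all $i<r$. A \emph{violation} is a set of coloured triples of one of the following two kinds:
\begin{itemize}
\item[(V1)] the triples $(o,p,p)$ and $(p,o,o)$, where $o\sim p$ and $\chi$ vanishes on both;
\item[(V2)] the triples $(o,p_i,p_i)$, $(o,q_j,q_j)$, and $(o,p_i,q_j)$ for $1\leq i,j\leq n$, where $p_1,\dots,p_n$ and $q_1,\dots,q_n$ are $o$-chains and the matrix $(\theta(o,p_i,q_j))_{i,j}$ belongs to $P$.
\end{itemize}
A colouring without violations is \emph{proper}.
\end{defn}

A violation has at most $b$ triples. Whether a set of triples is a violation depends only on their colours and on the structure induced on their entries, so the notion also applies to partial colourings.

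\begin{prop}\label{prop:colourable}
If $P$ is solvable, then every member of $\cK$ has a proper colouring.
\end{prop}
\begin{proof}
Let $f\colon\Z^2\to\{0,1\}$ avoid $P$, and let $A\in\cK$. Choose a hierarchy inducing $A$, and orient its direction system as in Lemma~\ref{lem:orient}. Put $\chi(o,p,q):=1$ iff $o\sim p$ and the edge between $[o]_\lambda$ and $[p]_\lambda$, where $\lambda=d(o,p)$, is oriented away from $[o]_\lambda$. This excludes (V1).

Fix $o$. All $p$ with $o\to p$ and the same value $d(o,p)$ have the same direction $\delta(o,p)$, and hence the same value $k(o,p)$. Therefore
$$g_o(d(o,p)):=k(o,p)\qquad\text{whenever }o\to p$$
defines a partial function $g_o$ on $\Q\cup\{\infty\}$. Its domain is finite, and $g_o(\lambda)>\lambda$ for every $\lambda$ in the domain. Let $h_o(\lambda)\geq0$ be the number of times that $g_o$ can be applied in succession, starting from $\lambda$. Set
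$$\theta(o,p,q):=f\big(-h_o(d(o,p)),\,-h_o(d(o,q))\big).$$
Along an $o$-chain we have $d(o,p_{i+1})=g_o(d(o,p_i))$, so the numbers $-h_o(d(o,p_i))$ are consecutive integers in increasing order. Thus every matrix considered in (V2) is a block of $f$, and does not belong to $P$.
\end{proof}

\begin{defn}
For $m\geq1$, the \emph{standard hierarchy} on $\{0,1\}^m$ is defined as follows. For $o\neq p$, the level $d(o,p)$ is the first position in which $o$ and $p$ differ. All siblings are adjacent; since a node has at most one sibling, this determines the directions. The front of the direction at a node of level $\lambda$ consists of all nodes of level $\lambda+1$ above that node. We write $K_m$ for the induced member of $\cK$.
\end{defn}

In the standard hierarchy any two distinct points $o,p$ are linked, and $k(o,p)=d(o,p)+1$.

\begin{prop}\label{prop:knockout}
If every $K_m$ has a proper colouring, then $P$ is solvable.
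\end{prop}
\begin{proof}
Fix a proper colouring of $K_m$. We show by downward induction on $r\leq m$ that every word of length $r$ is a prefix of a point $o$ for which there are $p_{r+1},\dots,p_m$ with $d(o,p_i)=i$ and $o\to p_i$. For $r=m$ there is nothing to show. For a word $w$ of length $r<m$, take such points $o$ and $o'$ for $w0$ and $w1$. They are linked, and $d(o,o')=r+1$. Since (V1) does not occur, we have $o\to o'$ or $o'\to o$. In the first case $o$ is as required, with $p_{r+1}:=o'$, and the second case is symmetric.

For $r=0$ we obtain an $o$-chain $p_1,\dots,p_m$. Since (V2) does not occur, the map $(i,j)\mapsto\theta(o,p_i,p_j)$ on $\{1,\dots,m\}^2$ avoids $P$.
\end{proof}

For Question~\ref{quest:Lachlan} we need to know that one structure with three points generates all $K_m$. Let $T$ be the substructure of $K_2$ on $\{00,01,10\}$. Its substructure on $\{00,10\}$ is isomorphic to $K_1$.

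\begin{lem}\label{lem:generate}
Let $J$ be a $\sigma$-structure whose finite substructures belong to $\cK$. Suppose that $K_1$ embeds into $J$, and that every embedding of the substructure $\{00,10\}$ of $T$ into $J$ extends to $T$. Then every $K_m$ embeds into $J$.
\end{lem}
\begin{proof}
Suppose that $K_m\subseteq J$. For $o\in K_m$, let $\bar o$ be obtained from $o$ by changing the last bit. The pair $(o,\bar o)$ is a copy of $(00,10)$, so there is $o'\in J$ such that $(o,o',\bar o)$ is a copy of $(00,01,10)$. By Lemma~\ref{lem:extend}, the standard hierarchy on $K_m$ extends to a hierarchy inducing the substructure of $J$ on all points $o$ and $o'$. In it, the relations of $T$ give
$$o\sim o',\qquad d(o,o')=k(o,\bar o)=m+1,\qquad k(o',\bar o)=d(o',o)=m+1,$$
and they show that $k(o,o')$ and $k(o',o)$ are finite.

Rename $o$ as $o0$ and $o'$ as $o1$. Then $d$ is the standard level function on $\{0,1\}^{m+1}$, and all siblings are adjacent. Consider distinct points $u,p$, and let $\lambda=d(u,p)$. If $\lambda<m$, then the nodes of levels $\lambda$ and $\lambda+1$ all contain points of $K_m$, and so $k(u,p)=\lambda+1$. If $\lambda=m$, then $k(u,p)=m+1$ by the displayed equations. If $\lambda=m+1$, then $m+1<k(u,p)<\infty$. Hence $F$ and all the preorders $\leq_u$ are those of $K_{m+1}$.
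\end{proof}

\section{The Reduction}
\label{sect:reduction}

\subsection{The class $\cU_P$}

The signature $\tau$ does not depend on $P$. It has five unary symbols, which we call \emph{sorts}: $O$ (\emph{anchors}), $Z$ (\emph{tokens}), $W$ (\emph{separators}), $X$, and $Y$. Writing $V$ for $O\cup Z$, its other symbols are the following:
\begin{itemize}
\item binary symbols $E_{ij}$ and ternary symbols $R_{ijl}$ on $V$, for $R\in\sigma$ and $i,j,l\in\{1,2,3\}$;
\item a binary symbol $G$ on $Z$;
\item a binary symbol $<$ on $W$, and two binary symbols $S_1,S_2$ on $W\times Z$;
\item a binary symbol on $(X\cup Y)\times Z$, read ``$z$ is \emph{active} for $x$'';
\item two ternary symbols on $X\times Y\times Z$. The pair of their truth values at $(x,y,z)$ is called the \emph{$(x,y)$-colour} of $z$.
\end{itemize}

Each element of $V$ will stand for a triple of points of a member of $\cK$. This allows us to colour triples by ternary relations, although the colours depend on two further parameters.

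\begin{defn}
Let $\cU_P$ be the class of finite $\tau$-structures satisfying the following.
\begin{itemize}
\item[(U1)] The sorts partition the domain, and each relation holds only on tuples of the sorts listed for it.
\item[(U2)] There are $A\in\cK$ and a map $\pi=(\pi_1,\pi_2,\pi_3)\colon V\to A^3$ such that
$$E_{ij}(v,v')\iff\pi_i(v)=\pi_j(v'),\qquad R_{ijl}(v,v',v'')\iff R(\pi_i(v),\pi_j(v'),\pi_l(v'')).$$
For every anchor $v$ we have $\pi_1(v)=\pi_2(v)=\pi_3(v)$.
\item[(U3)] $G$ is symmetric and irreflexive, and $<$ is a strict linear order on $W$. If $S_1(w,z)$ and $S_2(w,z')$, then $z\neq z'$ and not $G(z,z')$.
\item[(U4)] Let $x\in X$ and $y\in Y$, and let $Q$ be a $G$-clique of tokens which are all active for both $x$ and $y$. Then tokens in $Q$ with the same image under $\pi$ have the same $(x,y)$-colour, and the resulting partial colouring of $A^3$ contains no violation.
\end{itemize}
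\end{defn}

In (U2) we may assume that every point of $A$ is of the form $\pi_i(v)$. Then $A$ is determined up to isomorphism as a quotient of $V\times\{1,2,3\}$, and we call it the \emph{base} of the structure. Condition (U2) is universal. It says that the $E_{ij}$ define an equivalence relation on $V\times\{1,2,3\}$ which identifies the three copies of each anchor and is compatible with the $R_{ijl}$, and that the quotient satisfies (K1)--(K6). In (U4) it suffices to consider cliques with at most $b$ elements, so this condition is universal as well.

We can therefore compute from $P$ a finite set $\cN_P$ with $\cU_P=\Forb(\cN_P)$. Let $\cA_P$ consist of the members of $\cU_P$ with at most $4b+1$ elements, one from each isomorphism class.

\begin{prop}\label{prop:positive}
The class $\cU_P$ has the joint embedding property. If $P$ is solvable, then it has strong amalgamation.
\end{prop}
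\begin{proof}
Let $U_1,U_2\in\cU_P$ agree on $U_0=U_1\cap U_2$, and assume that $P$ is solvable or that $U_0$ is empty. We define a structure on the set $U_1\cup U_2$ which induces $U_1$ and $U_2$.

The base of $U_0$ embeds naturally into the bases of $U_1$ and $U_2$. By Proposition~\ref{prop:K}, these have an amalgam $A\in\cK$. The two maps $\pi$ combine to a map into $A^3$, and we define the relations $E_{ij}$ and $R_{ijl}$ by (U2). Extend the two orders $<$ to a linear order on all separators. For $G$, $S_1$, $S_2$, and activity, take the union of the relations of $U_1$ and $U_2$. Elements which are pairwise related by these four relations lie together in $U_1$ or together in $U_2$. In particular, (U3) holds, and every $G$-clique is contained in $U_1$ or in $U_2$.

It remains to define the $(x,y)$-colours for $x\in X$ and $y\in Y$.
\begin{itemize}
\item If $x,y\in U_0$, then the colours of all tokens are already given. Condition (U4) holds because every clique lies in $U_1$ or in $U_2$.
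\item Suppose that $x,y$ lie in the same $U_i$, but not both in $U_0$. Then all tokens active for both lie in $U_i$. We keep the colours of the tokens in $U_i$ and colour the other tokens arbitrarily.
\item Otherwise, one of $x,y$ lies in $U_1\setminus U_0$ and the other in $U_2\setminus U_0$, and no $(x,y)$-colour is given. If $U_0$ is empty, then no token is active for both, and we colour arbitrarily. If $P$ is solvable, then $A$ has a proper colouring by Proposition~\ref{prop:colourable}, and we give each token $z$ the colour of $\pi(z)$.
\end{itemize}
In each case (U4) is satisfied.
\end{proof}

\subsection{Amalgamation classes inside $\cU_P$}

\begin{prop}\label{prop:negative}
If there is an amalgamation class $\cC$ with $\cA_P\subseteq\cC\subseteq\cU_P$, then $P$ is solvable.
\end{prop}
\begin{proof}
Fix $m\geq1$. By Proposition~\ref{prop:knockout}, it suffices to find a proper colouring of $K_m$.

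Let $M$ be the Fra\"iss\'e limit of $\cC$. The anchors of $M$, modulo $E_{11}$, form a $\sigma$-structure $J$ whose finite substructures belong to $\cK$. By (U1) and (U2), the $\tau$-structure on a set of anchors is determined by their images in $J$. The structure consisting of three anchors with base $T$ belongs to $\cC$, so by the extension property $J$ satisfies the hypotheses of Lemma~\ref{lem:generate}. Thus $K_m$ embeds into $J$. Choose one anchor of $M$ for each point of a copy of $K_m$, and call the set of these anchors $\Omega$.

We next describe a structure $U\in\cU_P$ with base $K_m$ and with anchors $\Omega$. Its set $\Theta$ of tokens consists of
\begin{itemize}
\item a token $z_a$ for every triple $a\in K_m^3$;
\item a token $z_{a,I}$ for every $I\subseteq K_m^3$ with $|I|\leq b$ and every $a\in I$.
\end{itemize}
We put $\pi(z_a)=\pi(z_{a,I})=a$. The graph $G$ joins $z_a$ to each $z_{a,I}$, and it joins $z_{a,I}$ to $z_{a',I}$ for $a\neq a'$. It has no further edges, so its cliques have at most $b$ elements. For each pair of distinct non-adjacent tokens, listed as $z,z'$ in some order, there is a separator $w$ which is $S_1$-related only to $z$ and $S_2$-related only to $z'$. The separators are ordered arbitrarily. Finally, there is one element $x$ of sort $X$, and all tokens are active for it. There is no element of sort $Y$, so (U4) holds vacuously.

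For $\Theta'\subseteq\Theta$, let $U[\Theta']$ be obtained from $U$ by deleting the tokens outside $\Theta'$. We claim that $U[\Theta']\in\cC$, and prove this by induction on $|\Theta'|$.

Suppose first that $\Theta'$ is a clique, possibly empty. Let $\Omega'\subseteq\Omega$ be the set of anchors which represent entries of the triples $\pi(z)$ for $z\in\Theta'$. The substructure of $U$ on $\Omega'\cup\Theta'\cup\{x\}$ has at most $4b+1$ elements. Hence it belongs to $\cC$, and it has an embedding into $M$ which fixes $\Omega'$ pointwise. Extending this map by the identity on $\Omega$ gives an embedding of $\Omega\cup\Theta'\cup\{x\}$. Indeed, the relations between a token and the anchors are determined by the three anchors representing its entries, and $x$ is not related to anchors.

We now embed the separators in increasing order. If $w$ is the next one and $w^-$ is its predecessor, then the substructure on $\Theta'\cup\{w^-,w\}$ has at most $b+2$ elements. So the extension property supplies an image of $w$ which is greater than that of $w^-$ and correctly related to the image of $\Theta'$. For the first separator we omit $w^-$. Since separators are related only to tokens and to each other, this yields an embedding of $U[\Theta']$ into $M$.

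Suppose now that $\Theta'$ contains distinct non-adjacent tokens $z,z'$. By induction, the structures $U[\Theta'\setminus\{z\}]$ and $U[\Theta'\setminus\{z'\}]$ belong to $\cC$. Amalgamate them in $\cC$ over their intersection, which contains all anchors and all separators. By (U3), the separator of this pair forces the images of $z$ and $z'$ to be distinct and non-adjacent. By (U1), the only other relations which can involve both are the $E_{ij}$ and $R_{ijl}$, and these are determined by the anchors. So the amalgam contains a copy of $U[\Theta']$, which proves the claim.

In particular, the substructure of $U$ on $\Theta\cup\{x\}$ belongs to $\cC$. The same argument with an element $y$ of sort $Y$ in place of $x$ shows that $\cC$ contains the corresponding structure on $\Theta\cup\{y\}$. Amalgamate these two in $\cC$ over $\Theta$. In the amalgam, all tokens of $\Theta$ are active for both $x$ and $y$.

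Give each $a\in K_m^3$ the $(x,y)$-colour of $z_a$. By (U4), applied to the clique $\{z_a,z_{a,I}\}$, this is also the $(x,y)$-colour of every $z_{a,I}$. If a set $I$ of triples were a violation, then $|I|\leq b$, and the clique $\{z_{a,I}\mid a\in I\}$ would contradict (U4). Hence the colouring is proper.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Compute a tiling problem $P$ from the machine by Theorem~\ref{thm:Berger}, and return $\cA_P$ and $\cN_P$. The assertions follow from Propositions~\ref{prop:positive} and~\ref{prop:negative}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
An amalgamation class contains no member of $\cN$ iff it is contained in $\Forb(\cN)$. So all three hardness statements follow from Theorem~\ref{thm:main}.

For the upper bounds, note that if $A$ and $B$ have a (strong) amalgam in a class closed under substructures, then they have one with at most $|A|+|B|$ elements. Hence a failure of (strong) amalgamation in $\Forb(\cN)$ can be verified by a finite search. Similarly, introduce a propositional variable for each isomorphism type of finite $\tau$-structures. The existence of an amalgamation class containing $\cA$ and no member of $\cN$ is then the satisfiability of a computable set of finite clauses. By compactness, its non-existence is a $\Sigma^0_1$ condition.
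\end{proof}

\section{Open Problems}
\label{sect:open}

Proposition~\ref{prop:binary} concerns only the amalgamation problem, and our construction depends on the ternary structure of a tree. This leaves one arity open for Lachlan's problem.

\begin{quest}
Is the problem in Question~\ref{quest:Lachlan} decidable for signatures of arity two?
\end{quest}

The signature $\tau$ is fixed, but large.

\begin{quest}
Is the amalgamation property decidable for finitely bounded classes of $3$-uniform hypergraphs?
\end{quest}

Theorem~\ref{thm:main} shows that the presentations by bounds of the structures in Conjecture~\ref{conj:BP} cannot be enumerated. It does not exclude that a smaller, effective family of presentations describes the same computational problems.

\begin{quest}
Is there a recursively enumerable family of finite sets $\cN$, each defining an amalgamation class, such that every CSP in the scope of Conjecture~\ref{conj:BP} is the CSP of a structure first-order definable in one of the corresponding Fra\"iss\'e limits?
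\end{quest}

\end{document}
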